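\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}
\renewcommand{\Re}{\mathop{\mathrm{Re}}\nolimits}
\renewcommand{\Im}{\mathop{\mathrm{Im}}\nolimits}

\title[]{Monge-Amp\`ere measures and Bergman kernels on generic CR submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a generic $\mathcal C^2$ submanifold of a compact K\"ahler manifold, possibly with generic corners, endowed with a $\mathcal C^2$ weight. The codimension and the Levi form are arbitrary. We compute the Monge-Amp\`ere measure of the associated envelope. On each stratum it is carried by an open set, where it has a continuous density given by the integral of a Levi determinant over a convex set of conormal vectors. In the polarized case we obtain, at every point of this open set, the asymptotics and the scaling limit of the Bergman kernels of measures supported on $K$. The limit is a superposition of Bargmann-Fock kernels.
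\end{abstract}

\maketitle

\noindent{\bf Keywords:} Monge-Amp\`ere measure, generic CR submanifold, Bergman kernel, universality.

\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$. We use the convention $dd^c=\frac i\pi\partial\bar\partial$ and put $\MA(u):=(\omega+dd^cu)^n$. Vu \cite{Vu} proved that a measure of the right mass with an $L^p$ density, $p>1$, on a generic $\mathcal C^3$ submanifold equals $\MA(u)$ for a H\"older continuous $\omega$-p.s.h.\ function $u$. The basic examples of Monge-Amp\`ere measures carried by submanifolds are equilibrium measures. In this paper we compute them in every codimension, and we show that they govern the Bergman kernels point by point.

For a compact set $K\subset X$ and a continuous function $q$ on $K$, put
$$V:=\sup\{u:\ u \text{ is $\omega$-p.s.h. on } X,\ u\le q \text{ on } K\}.$$
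The pair $(K,q)$ is \emph{regular} if $V$ is finite and continuous. Then $\MA(V)$ is its \emph{equilibrium measure}. A function $u$ is \emph{strictly} $\omega$-p.s.h.\ if $\omega+dd^cu\ge\epsilon\omega$ for some $\epsilon>0$. The \emph{bulk} is the set of points $a\in K$ near which there is a strictly $\omega$-p.s.h.\ function $u\le V$ with $u(a)=q(a)$. No regularity is asked of $u$. For instance, if $q=0$, the bulk is all of $K$.

\begin{definition}\label{def}
Let $0\le e\le d\le n$ and $\Gamma:=(-\infty,0]^e\times\{0\}^{d-e}\subset\R^d$. The pair $(K,q)$ is generic of type $(d,e)$ at $a\in K$ if there are a neighborhood $U$ of $a$ and a $\mathcal C^2$ map $\rho:U\to\R^d$ with
$$\rho(a)=0,\qquad \partial\rho_1\wedge\dots\wedge\partial\rho_d\ne0 \text{ on } U,\qquad K\cap U=\rho^{-1}(\Gamma),$$
and if $q$ extends to a $\mathcal C^2$ function on $U$. We fix such an extension, still denoted by $q$, and put $S:=\rho^{-1}(0)$ and $m:=n-d$.
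\end{definition}

Thus $S$ is a generic submanifold of codimension $d$, and $K=S$ near $a$ when $e=0$. The type $(1,1)$ describes a boundary point of a domain, and the type $(0,0)$ an interior point. A pair which is generic at each point of $K$ is regular, see Corollary \ref{regular}.

For $b\in S$ let $H_b:=\ker\partial\rho(b)$ be the complex tangent space of $S$. For $\xi\in\R^d$ set
$$\omega_\xi:=\omega+dd^cq+\sum_j\xi_j\,dd^c\rho_j,$$
and let $J_b(\xi)$ be the determinant of $\omega_\xi|_{H_b}$ with respect to $\omega|_{H_b}$. Define
\begin{equation}\label{body}
B_b:=\big\{\xi\in\R^d:\ \omega_\xi>0 \text{ on } H_b,\ \text{ and } V-q\ge\langle\xi,\rho\rangle+c|\rho| \text{ near $b$ for some } c>0\big\},
\end{equation}
and let $p_b(y):=\sup_{\xi\in B_b}\langle\xi,y\rangle$. Since $V\le q$ on $K$, we have $\xi_1,\dots,\xi_e>0$ on $B_b$. Finally, consider the following volume measures on $S$ and on $K\cap U$:
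$$\sigma:=\frac1{m!}\,|d^c\rho_1\wedge\dots\wedge d^c\rho_d\wedge\omega^m|,\qquad
\sigma_K:=\frac1{m!}\,|d\rho_1\wedge\dots\wedge d\rho_e\wedge d^c\rho_1\wedge\dots\wedge d^c\rho_d\wedge\omega^m|.$$
When $d=0$, the space $\R^0$ is a point of mass one.

\begin{theorem}\label{thmA}
Let $(K,q)$ be regular.

$(i)$ The measure $\MA(V)$ is carried by the bulk.

\noindent Suppose moreover that $(K,q)$ is generic at some point, and let $S$ be as above.

$(ii)$ A point $b\in S$ is in the bulk if and only if $B_b\neq\varnothing$. These points form an open subset of $S$. On this subset, $B_b$ is a bounded convex open set which varies continuously with $b$ for the Hausdorff distance, and
\begin{equation}\label{cone}
V(P)-q(P)=p_b(\rho(P))+o(|\rho(P)|)\quad\text{as } P\to b \text{ in } X.
\end{equation}

$(iii)$ We have $\displaystyle \mathbf 1_S\,\MA(V)=n!\Big(\int_{B_b}J_b(\xi)\,d\xi\Big)\,\sigma$.
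\end{theorem}

Assume now that $\omega$ is the Chern form of a Hermitian holomorphic line bundle $L$. A finite positive measure $\mu$ on $K$ defines the norm $\|s\|^2:=\int|s|^2e^{-2kq}d\mu$ on $H^0(X,L^k)$. It is a \emph{Bernstein-Markov measure} if for each $\epsilon>0$ we have $\sup_K|s|e^{-kq}\le C_\epsilon e^{\epsilon k}\|s\|$ for all $k$ and $s$. If $(s_j)$ is an orthonormal basis, the \emph{Bergman function} is $\mathscr B_k:=\sum|s_j|^2e^{-2kq}$.

Each point $b\in S$ has \emph{normal coordinates} $\zeta=(z,w)\in\C^d\times\C^m$, $z=x+iy$, and a holomorphic \emph{normal frame} $\mathbf e_b$ of $L$, see Section \ref{secB}. They satisfy $\omega=dd^c|w|^2$ on $H_b$ and
$$\rho=y+\Lambda_b(\zeta)+o(|\zeta|^2),\qquad q-\log|\mathbf e_b|=A_b(\zeta)+o(|\zeta|^2),$$
where $A_b$ and the $d$ components of $\Lambda_b$ are Hermitian forms. Write $s_j=s_{j,b}\,\mathbf e_b^k$ and
$$\Pi_k^b(\zeta,\zeta'):=\sum_j s_{j,b}(\zeta)\overline{s_{j,b}(\zeta')},\qquad D_k(z,w):=(z/k,\,w/\sqrt k).$$
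Let $A_\xi(w,w')$ be the Hermitian form $A_a+\langle\xi,\Lambda_a\rangle$ restricted to $\{z=0\}$. It represents $\omega_\xi|_{H_a}$. Put $\lambda(\xi):=\prod_{j\le e}2\xi_j$. Here is our main theorem.

\begin{theorem}\label{thmB}
Let $(K,q)$ be regular, and generic of type $(d,e)$ at a point $a$ of the bulk. Let $\mu$ be a Bernstein-Markov measure such that $\mu=f\sigma_K$ near $a$, with $f$ continuous and $f(a)>0$. Then for every sequence $b_k\to a$ in $S$,
\begin{equation}\label{limit}
\frac{\Pi_k^{b_k}(D_k\zeta,D_k\zeta')}{k^{n+e}}\longrightarrow\frac1{f(a)}\int_{B_a}e^{-i\langle\xi,z-\bar z'\rangle+2A_\xi(w,w')}J_a(\xi)\lambda(\xi)\,d\xi
\end{equation}
locally uniformly on $\C^n\times\C^n$. In particular, $k^{-n-e}\mathscr B_k(b_k)\to f(a)^{-1}\int_{B_a}J_a\lambda\,d\xi$.
\end{theorem}

So the normalized limit depends on $\mu$ only through $(K,q)$. The correlation functions of the determinantal point process defined by $(L^k,q,\mu)$ are determinants formed with $\Pi_k$. Hence they have a universal limit too. We single out two cases.

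\begin{corollary}\label{corS}
Let $K$ be a compact generic $\mathcal C^2$ submanifold without boundary, of any codimension. Let $q\in\mathcal C^2(K)$ and let $\mu$ be a volume measure on $K$ with a continuous positive density. Then $\sup_K\mathscr B_k=O(k^n)$ and
$$n!\,k^{-n}\mathscr B_k\,\mu\longrightarrow\MA(V)\quad\text{in total variation.}$$
The densities converge locally uniformly on the bulk. If $q=0$, they converge uniformly on $K$ to a positive continuous function.
\end{corollary}

\begin{corollary}\label{corD}
Let $\Omega\Subset\C^n$ be a strictly pseudoconvex domain with a $\mathcal C^2$ defining function $\rho$, such that $\overline\Omega$ is polynomially convex. Then the Siciak extremal function of $\overline\Omega$ has an exterior derivative $T$ with respect to $\rho$ at each point of $\partial\Omega$, and $T$ is continuous and positive. Let $\mathscr B_k$ be the Bergman function of the polynomials of degree $\le k$ in $L^2(\mu)$, where $\mu$ is a continuous positive volume form on $\partial\Omega$, respectively on $\overline\Omega$. Then, uniformly on $\partial\Omega$,
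$$\frac{\mathscr B_k\,\mu}{k^n}\to\frac{T^n}{n!}\,d^c\rho\wedge(dd^c\rho)^{n-1},\quad\text{respectively}\quad
\frac{\mathscr B_k\,\mu}{k^{n+1}}\to\frac{2\,T^{n+1}}{(n+1)(n-1)!}\,d\rho\wedge d^c\rho\wedge(dd^c\rho)^{n-1}.$$
\end{corollary}

Let us compare these statements with earlier work. The \emph{weak} convergence of $n!\,k^{-n}\mathscr B_k\mu$ to $\MA(V)$ holds for all Bernstein-Markov measures, by Berman, Boucksom and Witt Nystr\"om \cite{BBW}. In dimension one, pointwise asymptotics and universality go back to Totik \cite{To1,To2} and Lubinsky \cite{Lu}, among others. Corollary \ref{corD} is a version in $\C^n$ of the results of \cite{To2} on curves and domains. In higher dimension, the case $d=0$ is due to Berman \cite{Be1}.

At the other extreme $d=n$, Bedford and Taylor \cite{BT} expressed the equilibrium density of a set in $\R^n$ through volumes of convex bodies, see also \cite{BLMR}. The kernels were studied for the ball and the simplex in \cite{Xu,KL}, see also \cite{Hu}. Berman and Ortega-Cerd\`a \cite{BO} proved that $\mathscr B_k$ is of order $k^n$ on compact real algebraic manifolds and conjectured its pointwise convergence.

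Our main concern is the range $0<d<n$, where $S$ has both complex and totally real directions and its Levi form enters the answer. Here Marinescu and Vu \cite{MV} obtained polynomial upper bounds for $\mathscr B_k$, which are sharp when $d=n$. Berman \cite{Be2} obtained scaling limits at the boundary of a pseudoconcave domain under a compatibility condition between the curvature and the Levi form. Integrals of $J_b(\xi)$ also occur in the Morse inequalities of \cite{HM}. In those two works the domain of integration is read off from the curvature. In general it depends on the global geometry of $(K,q)$, and finding it is the main difficulty. We know of no earlier pointwise limit for a general submanifold in this range, even for a hypersurface.

The inverse problem, in which the density of $\MA(u)$ on $S$ is prescribed, is the one studied in \cite{Vu}. Berman asked for the optimal regularity of $u$ when $S$ is totally real, and $u$ is expected to be Lipschitz, see \cite[Sec.~3.3]{DGZ}. We do not settle that question.

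The proofs go as follows. No holomorphic map preserves $S$ in general. However, an affine map close to the identity can be chosen to preserve $\rho$ and $q$ up to a small \emph{quadratic} error, and a strictly $\omega$-p.s.h.\ function absorbs such an error. This is a second order form of Walsh's translation argument \cite{Wa}. It allows us to place a function of $\rho$ alone between $V-q$ and $u-q$, where $u$ is any strictly $\omega$-p.s.h.\ minorant of $V$. That function is semiconvex, and its subgradients fill $B_b$. This gives \eqref{cone}. The expansion \eqref{cone} then bounds the spectrum of any limit of rescaled sections. Conversely, it provides a weight for which H\"ormander's estimate realizes each frequency in $B_b$. This last part follows the scheme of \cite{Be1}, and the Gaussian factor used in it comes from \cite{BO}.

Section \ref{secE} contains the proof of Theorem \ref{thmA}$(ii)$. We compute the equilibrium measure in Section \ref{secM}. Bergman kernels are treated in Section \ref{secB}.

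\section{Envelopes near a generic submanifold}\label{secE}

Let $(K,q)$ be generic at $a$. We shrink $U$ to a coordinate ball centered at $a=0$, identify points with their coordinates, and write $\B_r$ for the ball of center $a$ and radius $r$. Let $\phi$ be a potential of $\omega$ on $U$. Put $Q:=\phi+q$ and $\delta:=\dist(\rho,\Gamma)\le|\rho|$. The letters $C$ and $c$ denote positive constants which may change from line to line.

The first lemma is close to an estimate of Sadullaev and Zeriahi \cite{SZ}, who use attached discs. We argue with straight lines instead.

\begin{lemma}\label{growth}
Let $\overline\B_{3r}\subset U$. There is a constant $C$, depending on $q$ only through a bound for its $\mathcal C^2$ norm, with the following property. If $u$ is $\omega$-p.s.h.\ on $U$, $u\le q$ on $K\cap U$ and $u\le M$ with $M\ge0$, then $u-q\le C(1+M)\delta$ on $\B_r$.
\end{lemma}

\begin{proof}
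Put $M':=1+M$. Choose a smooth $\chi\ge0$ which vanishes on $\B_r$ and is so large outside $\B_{2r}$ that $g:=u-q-M'\chi\le0$ there. We have $g\le CM'$ and $dd^cg\ge-CM'dd^c|P|^2$. For $\tau>0$ let $N:=\sup_{\B_{3r}}g/(\delta+\tau)$. It suffices to prove that $N\le CM'$. Assume $N>0$. The supremum is attained at some $P\in\overline\B_{2r}$, and $t:=\delta(P)>0$ because $g\le0$ on $K$. Let $R>0$ be a small constant, fixed below. If $t\ge R/2$, then $N\le CM'/R$. So assume $t<R/2$.

Let $y_0\in\Gamma$ be the point nearest to $\rho(P)$. As $\partial\rho(P)$ is onto, there is $v\in\C^n$ with $|v|\le C$ such that $d\rho_P(v)=0$ and $d\rho_P(iv)=(\rho(P)-y_0)/t$. Put $\gamma(s):=P+(s-it)v$. For real $s$ we have $\rho(\gamma(s))=y_0+O(s^2+t^2)$. The function $\psi(s):=g(\gamma(s))+CM'|s|^2$ is subharmonic near the closed half-disc $\{|s|\le R,\ \Im s\ge0\}$. It is at most $CM'$ on the half-circle, and at most $N\tau+C(N+M')(s^2+t^2)$ on the diameter.

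The harmonic measure of the half-disc at $it$ gives mass at most $Ct/R$ to the half-circle. Its density on the diameter is at most $t/\pi(s^2+t^2)$. Hence
$$N(t+\tau)=g(P)\le\psi(it)\le N\tau+C(N+M')Rt+CM't/R.$$
Choosing $R$ with $CR\le1/2$, we get $N\le CM'$.
\end{proof}

\begin{corollary}\label{regular}
If $(K,q)$ is generic at every point of $K$, then it is regular.
\end{corollary}

\begin{proof}
Let $u$ be a competitor in the definition of $V$ and $M:=\max(0,\sup_Xu)$. By Lemma \ref{growth}, $u\le C+M/2$ on a fixed nonempty open set. The compactness of normalized $\omega$-p.s.h.\ functions gives $\sup_Xu\le C+M/2$ with another constant. So $V$ is bounded. Lemma \ref{growth} now shows that its upper semicontinuous regularization is $\le q$ on $K$, hence equal to $V$. Each competitor $u$ is a decreasing limit of smooth $\omega$-p.s.h.\ functions $u_j$, see \cite{BK}. For $\epsilon>0$ and $j$ large, $u_j-\epsilon$ is a competitor by Dini's argument. So $V$ is also lower semicontinuous.
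\end{proof}

From now on $(K,q)$ is regular. By Lemma \ref{growth},
\begin{equation}\label{lip}
V-q\le C_0\,\delta\quad\text{near } a.
\end{equation}
We will use the following gluing principle:
\begin{equation}\label{glue}
\text{if $u$ is $\omega$-p.s.h.\ near $\overline\B_r$, $u\le q$ on $K\cap\B_r$ and $u<V$ on $\partial\B_r$, then $u\le V$ on $\B_r$.}
\end{equation}
Indeed, the function equal to $\max(u,V)$ on $\B_r$ and to $V$ elsewhere is a competitor.

The next lemma is the key point of the paper.

\begin{lemma}\label{slide}
Let $u\le V$ be strictly $\omega$-p.s.h.\ near $a$. Then for all $P,P'$ in some neighborhood of $a$,
$$(u-q)(P)\le(V-q)(P')+C_0|\rho(P)-\rho(P')|.$$
\end{lemma}

\begin{proof}
Choose $r,\eta>0$ such that, on $\B_{2r}$, the inequality \eqref{lip} holds, $u\le V$, and $\tilde u:=u+\phi$ satisfies $dd^c\tilde u\ge2\eta\,dd^c|\zeta|^2$. Below, $o(1)$ refers to $P,P'\to a$. Since $\partial\rho$ has rank $d$, there is a complex affine map $T=\mathrm{id}+o(1)$ with $T(P')=P$ and $\partial\rho(P)\circ dT=\partial\rho(P')$. Let $\ell=o(1)$ be the real affine function such that $Q\circ T-\ell-Q$ vanishes at $P'$ together with its differential. The second derivatives of $\rho\circ T-\rho$ and $Q\circ T-Q$ tend to $0$ uniformly on $\overline\B_r$. Therefore, on $\overline\B_r$,
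\begin{equation}\label{quad}
\big|\rho\circ T-\rho-(\rho(P)-\rho(P'))\big|+|Q\circ T-\ell-Q|\le o(1)\,|\zeta-P'|^2.
\end{equation}
Consider
$$\psi:=\tilde u\circ T-\ell-\eta|\zeta-P'|^2-C_0|\rho(P)-\rho(P')|.$$
If $P,P'$ are close to $a$, this function is p.s.h.\ near $\overline\B_r$. By \eqref{quad} we have $\delta\circ T\le|\rho(P)-\rho(P')|+o(1)|\zeta-P'|^2$ on $K\cap\B_r$. As $\tilde u\le Q+C_0\delta$, a second use of \eqref{quad} gives $\psi\le Q$ on $K\cap\B_r$. On $\partial\B_r$, the continuity of $V$ gives
$$\psi\le(V+\phi)\circ T-\ell-\eta|\zeta-P'|^2<V+\phi.$$
By \eqref{glue}, $\psi(P')\le(V+\phi)(P')$. This is the desired inequality, because $\ell(P')=Q(P)-Q(P')$.
\end{proof}

\begin{proposition}\label{key}
Let $u\le V$ be strictly $\omega$-p.s.h.\ near $a$, with $u(a)=q(a)$. Then $B_a\ne\varnothing$. Moreover, for every $C_1>0$, we have $u-q\le p_a(\rho)+o(|\rho|)$ as $P\to a$ in the region $|P|\le C_1|\rho(P)|$.
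\end{proposition}

\begin{proof}
Subtracting $\eta|P|^2$ from $u$, with $\eta>0$ small, does not affect the statement. So we may assume that $u\le V-\eta|P|^2$ and $\omega+dd^cu\ge\epsilon\omega$ near a closed ball centered at $a$. For $\eta'>0$ small, the functions $u+\eta'\rho_j$, $1\le j\le d$, are strictly $\omega$-p.s.h. They are $\le q$ on $K$ and $<V$ on the boundary of the ball. By \eqref{glue} they are $\le V$.

Apply Lemma \ref{slide} to $u$ and to these $d$ functions. We obtain a smaller closed ball $\overline\B$ such that, with $C_2:=C_0+\eta'$ and
$$\Theta(y):=\max_{P\in\overline\B}\big[(u-q)(P)-C_2|\rho(P)-y|\big],\qquad y\in\R^d,$$
we have
\begin{equation}\label{sandwich}
u-q\le\Theta(\rho)\qquad\text{and}\qquad\Theta(\rho)+\eta'\max(0,\rho_1,\dots,\rho_d)\le V-q\qquad\text{on }\overline\B.
\end{equation}
The function $\Theta$ is $C_2$-Lipschitz. Let $P_y$ be a point where the maximum is attained. Testing with $P=a$ and using \eqref{lip}, we find
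$$-C_2|y|\le\Theta(y)\le C_2|y|-\eta|P_y|^2.$$
Thus $\Theta(0)=0$, and $P_y\to a$ as $y\to0$.

Suppose that a $\mathcal C^2$ function $\theta$ touches $\Theta$ from above at a point $y$ close to $0$. Put $\xi:=\nabla\theta(y)$, so that $|\xi|\le C_2$. For $P$ near $P_y$, the definition of $\Theta$ gives
$$(u-q)(P)\le\theta\big(y+\rho(P)-\rho(P_y)\big)+C_2|\rho(P_y)-y|,$$
with equality at $P_y$. Hence $u$ is touched from above at $P_y$ by a $\mathcal C^2$ function. It follows that
\begin{equation}\label{visc}
\omega_\xi+\frac i\pi\sum_{j,l}\partial_j\partial_l\theta(y)\,\partial\rho_j\wedge\bar\partial\rho_l\ge\epsilon\,\omega\quad\text{at } P_y.
\end{equation}

First test \eqref{visc} on vectors $v$ for which $\partial\rho(v)$ is real. This gives $D^2\theta(y)\ge-M$, with $M$ independent of $\theta$ and $y$. By the viscosity characterization of convex functions \cite[Lemma 1]{ALL}, $\Theta+M|y|^2$ is convex near $0$. Let $E$ be its subdifferential at $0$. Then
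\begin{equation}\label{subdiff}
\Theta(y)\ge\langle\xi,y\rangle-M|y|^2\ \text{ for }\xi\in E,\qquad\Theta(y)=\max_{\xi\in E}\langle\xi,y\rangle+o(|y|).
\end{equation}

Next test \eqref{visc} on $\ker\partial\rho(P_y)$. By Alexandrov's theorem, $\Theta$ is twice differentiable almost everywhere near $0$. At such a point it is touched from above by a quadratic polynomial. The set $E$ is the convex hull of the limits of $\nabla\Theta(y)$ as $y\to0$ through these points \cite[Th.~2.5.1]{Cl}. Hence $\omega_\xi\ge\epsilon\omega$ on $H_a$ for every $\xi\in E$.

Finally, let $\xi\in E$ and let $\xi'$ be a small vector with positive coordinates. Then $\eta'\max(0,y_1,\dots,y_d)\ge\langle\xi',y\rangle+c|y|$ for some $c>0$. By \eqref{sandwich} and \eqref{subdiff}, we get $\xi+\xi'\in B_a$. So $B_a\neq\varnothing$ and $E\subset\overline{B_a}$. The upper bound for $u-q$ follows from \eqref{sandwich} and \eqref{subdiff}.
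\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}$(ii)$]
Every point of $S$ can play the role of $a$, so we work at $a$. By \eqref{body} and \eqref{lip}, $B_a$ is convex, open and bounded. A compact subset $E$ of $B_a$ lies in the convex hull of finitely many points of $B_a$. If $p_E$ denotes its support function, it follows that
\begin{equation}\label{lower}
V-q\ge p_E(\rho)+c|\rho|\ \text{ near } a,\qquad E\subset B_b\ \text{ for } b\in S \text{ near } a.
\end{equation}
If $\xi\in B_a$ and $M$ is large, the function
\begin{equation}\label{v}
v:=q+\langle\xi,\rho\rangle+M|\rho|^2
\end{equation}
is strictly $\omega$-p.s.h.\ near $a$. Moreover $0\le V-v\le C|\rho|$ near $a$, and $v=q$ on $S$. Thus $a$ is in the bulk. The converse is in Proposition \ref{key}. The openness of the bulk in $S$ and the lower bound in \eqref{cone} follow from \eqref{lower}.

For the upper bound, fix $\tau\in(0,1)$ and put $u:=(1-\tau)V+\tau v$. This function satisfies the hypotheses of Proposition \ref{key}, and $0\le V-u\le C\tau|\rho|$ with $C$ independent of $\tau$. Let $P$ be close to $a$ and $y:=\rho(P)$. As $\rho$ is a submersion, there is $P'$ with $\rho(P')=y$ and $|P'|\le C_1|y|$. Lemma \ref{slide} and Proposition \ref{key} give
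\begin{align*}
(V-q)(P)&\le(u-q)(P)+C\tau|y|\le(V-q)(P')+C\tau|y|\\
&\le(u-q)(P')+2C\tau|y|\le p_a(y)+2C\tau|y|+o(|y|).
\end{align*}
As $\tau$ is arbitrary, \eqref{cone} holds at $a$.

Given $\epsilon>0$, \eqref{cone} shows that $\langle\xi,y\rangle\le p_a(y)+\epsilon|y|$ for all $y$ whenever $\xi\in B_b$ and $b$ is close to $a$. So $B_b$ lies in the closed $\epsilon$-neighborhood of $\overline{B_a}$. Together with \eqref{lower}, this proves the continuity of $B_b$.
\end{proof}

\section{The equilibrium measure}\label{secM}

We use the Bedford-Taylor theory as presented in \cite{GZ}. Demailly's inequality for the Monge-Amp\`ere measure of a maximum implies that, for bounded $\omega$-p.s.h.\ functions on an open set,
\begin{equation}\label{mono}
u_1\le u_2\quad\Longrightarrow\quad\mathbf 1_{\{u_1=u_2\}}\MA(u_1)\le\mathbf 1_{\{u_1=u_2\}}\MA(u_2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmA}$(i)$]
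For $\epsilon\in(0,1)$, let $u_\epsilon$ be the envelope of $(K,q)$ with respect to $(1-\epsilon)\omega$. Its upper semicontinuous regularization is $\le V$, hence equal to $u_\epsilon$. So $u_\epsilon$ is a bounded strictly $\omega$-p.s.h.\ minorant of $V$. The compact set $Z_\epsilon:=K\cap\{u_\epsilon=q\}$ is therefore contained in the bulk, and $u_\epsilon=V$ on it. By the usual balayage argument, the measure $((1-\epsilon)\omega+dd^cu_\epsilon)^n$ is carried by $Z_\epsilon$, see \cite[Prop.~1.10]{BB}. It is at most $\MA(u_\epsilon)$. By \eqref{mono}, $\MA(V)(Z_\epsilon)\ge(1-\epsilon)^n\int_X\omega^n$. It remains to let $\epsilon\to0$.
\end{proof}

\begin{lemma}\label{model}
Let $E\subset\R^d$ be a compact convex set with nonempty interior such that $\omega_\xi>0$ on $H_a$ for all $\xi\in E$. For $M$ large, $u_E:=q+p_E(\rho)+M|\rho|^2$ is $\omega$-p.s.h.\ near $a$, and
$$\mathbf 1_S\,\MA(u_E)=n!\Big(\int_EJ_b(\xi)\,d\xi\Big)\sigma\quad\text{near } a.$$
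\end{lemma}

\begin{proof}
Let $\Psi$ be the convolution of $p_E$ with a smooth probability density of compact support. It is smooth and convex, and $\Psi-p_E$ is bounded. The image of $\nabla\Psi$ lies in $E$ and contains the interior of $E$. So $\nabla\Psi$ maps $\det D^2\Psi\,dy$ to the Lebesgue measure on $E$.

Put $\Psi_t(y):=t\Psi(y/t)$ and $u_t:=q+\Psi_t(\rho)+M|\rho|^2$. Then $\omega+dd^cu_t=\alpha_t+\beta_t$, where
$$\alpha_t:=\omega_{\nabla\Psi_t(\rho)}+M\,dd^c|\rho|^2,\qquad\beta_t:=\frac i\pi\sum_{j,l}\partial_j\partial_l\Psi_t(\rho)\,\partial\rho_j\wedge\bar\partial\rho_l\ge0.$$
For $M$ large, the forms $\alpha_t$ are positive and uniformly bounded on a fixed neighborhood of $a$. As $u_t\to u_E$ uniformly, $u_E$ is $\omega$-p.s.h.\ and $\MA(u_t)\to\MA(u_E)$. Note that $\beta_t^{d+1}=0$.

Let $\Sigma_j$ be the $j$-th elementary symmetric function of the eigenvalues of $D^2\Psi_t$. The map $y\mapsto y/r+\nabla\Psi_t(y)$ is injective and sends $\{|y|<r\}$ into a fixed ball. Integrating its Jacobian gives $\sum_jr^{j-d}\int_{|y|<r}\Sigma_j\,dy\le C$. Hence, for $j<d$ and $r<1$, the measure $\beta_t^j\wedge\alpha_t^{n-j}$ has mass at most $Cr$ on $\{|\rho|<r\}$, uniformly in $t$. These terms put no mass on $S$ in the limit.

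The remaining term is
$$\binom nd\beta_t^d\wedge\alpha_t^m=\frac{n!}{m!}\det D^2\Psi_t(\rho)\bigwedge_{j=1}^d(d\rho_j\wedge d^c\rho_j)\wedge\alpha_t^m.$$
Integrate it against a test function, using $\rho$ as part of a coordinate system, and substitute $\rho=ty$. The form $dd^c|\rho|^2$ vanishes on $H_b$ for $b\in S$. So, by dominated convergence, this term tends to
$$n!\Big(\int_{\R^d}J_b(\nabla\Psi(y))\det D^2\Psi(y)\,dy\Big)\sigma=n!\Big(\int_EJ_b(\xi)\,d\xi\Big)\sigma.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}$(iii)$]
By $(i)$ and $(ii)$, both sides vanish outside the bulk. Let $a\in S$ be in the bulk. Then $V=q$ on $S$ near $a$. If $E\subset B_a$ is a compact convex set with nonempty interior, \eqref{lower} gives $u_E\le V$ near $a$, with equality on $S$. By \eqref{mono} and Lemma \ref{model},
$$\mathbf 1_S\,\MA(V)\ge n!\Big(\int_EJ_b\,d\xi\Big)\sigma\quad\text{near } a.$$

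Now let $E$ be the closed $\epsilon$-neighborhood of $\overline{B_a}$. By \eqref{cone}, $V\le u_E$ near $a$, with equality on $S$. For a suitable constant $C$, Lemma \ref{model} applies to $E$ and to the K\"ahler form $\omega':=(1+C\epsilon)\omega$. Using \eqref{mono} for $\omega'$, we obtain near $a$
$$\mathbf 1_S\,\MA(V)\le\mathbf 1_S(\omega'+dd^cV)^n\le\mathbf 1_S(\omega'+dd^cu_E)^n\le n!\Big(\int_{B_a}J_a\,d\xi+C'\epsilon\Big)\sigma.$$
So $\mathbf 1_S\MA(V)$ has a density with respect to $\sigma$ near $a$, whose essential limit at $a$ is $n!\int_{B_a}J_a\,d\xi$. This holds at each point of the bulk in $S$, and the formula follows.
\end{proof}

\section{Asymptotics of Bergman kernels}\label{secB}

We first construct the normal coordinates, at every point $P$ near $a$. In the fixed chart, the second order Taylor polynomial of $\rho_j-\rho_j(P)$ at $P$ is the sum of a Hermitian form and of $\Im z_j$, where $z_j$ is a holomorphic polynomial vanishing at $P$. Complete $z=(z_1,\dots,z_d)$ by affine functions $w$ vanishing at $P$, such that $\omega(P)=dd^c|w|^2$ on $\ker\partial\rho(P)$. Multiply a fixed frame of $L$ by the exponential of a holomorphic polynomial, so as to remove the pluriharmonic part of the Taylor polynomial of the weight. We obtain a chart $\zeta=(z,w)$ of fixed size and a frame $\mathbf e_P$, both depending continuously on $P$, with
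\begin{equation}\label{normal}
\rho-\rho(P)=y+\Lambda_P(\zeta)+o(|\zeta|^2),\qquad Q_P:=q-\log|\mathbf e_P|=A_P(\zeta)+o(|\zeta|^2).
\end{equation}
The remainders are uniform in $P$. If $P\in K$, then $K$ is parametrized near $P$ by $(x,w,t)$ with $t=\rho\in\Gamma$. In these parameters $\sigma_K=(1+o(1))\sigma^0$ as $\zeta\to0$, uniformly in $P$, where
$$\sigma^0:=(2\pi)^{-d}(2/\pi)^m\,dx\,dw\,dt_1\cdots dt_e.$$

Let $a,\mu,f$ and $b_k$ be as in Theorem \ref{thmB}. Put $A(w):=A_a(0,w)$ and $\rho^0(\zeta):=y+\Lambda_a(0,w)$. In the normal chart at $b_k$, \eqref{normal} and \eqref{cone} give
\begin{equation}\label{resc}
k\rho\circ D_k\to\rho^0,\qquad kQ_{b_k}\circ D_k\to A,\qquad k(V-q)\circ D_k\to p_a(\rho^0),
\end{equation}
locally uniformly on $\C^n$. The \emph{rescaling} of a section $s=s_{b_k}\mathbf e_{b_k}^k$ of $L^k$ is the function $k^{-(n+e)/2}s_{b_k}\circ D_k$. The rescalings of $K$ converge to the model $\{\rho^0\in\Gamma\}$. We parametrize the model by $(x,w,t)$ with $t=\rho^0$, and equip it with the measure $\sigma^0$.

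Let $\HH$ be the space of functions
\begin{equation}\label{fourier}
F(z,w)=\int_{B_a}e^{-i\langle\xi,z\rangle}g(\xi,w)\,d\xi,
\end{equation}
where $g(\xi,\cdot)$ is entire for almost every $\xi$ and the right-hand side below is finite. Plancherel's formula in $x$, followed by integration in $t$, gives
\begin{equation}\label{planch}
\|F\|_\HH^2:=\int_{\rho^0\in\Gamma}|F|^2e^{-2A}\,d\sigma^0=\Big(\frac2\pi\Big)^m\int_{B_a}\int_{\C^m}|g(\xi,w)|^2e^{-2A_\xi(w,w)}\,dw\,\frac{d\xi}{\lambda(\xi)}.
\end{equation}
The Fock space of the measure $(2/\pi)^me^{-2A_\xi(w,w)}dw$ has the reproducing kernel $J_a(\xi)e^{2A_\xi(w,w')}$. Hence $\HH$ is a Hilbert space of entire functions. Its reproducing kernel $\Pi_\infty$ is the integral appearing in \eqref{limit}.

The next lemma uses neither that $a$ is in the bulk nor the Bernstein-Markov property.

\begin{lemma}\label{nik}
Let $\chi:X\to[0,1]$ be continuous, with $\mathcal C^2$ norm at most $1$ on a fixed neighborhood of $a$. Let $s\in H^0(X,L^k)$, with $k$ large. Suppose that $|s|e^{-k(q+\chi)}$ attains its maximum $M$ over $K$ at a point $P$ close enough to $a$. Then $M^2\le Ck^{n+e}\|s\|^2$, with $C$ independent of $\chi$, $s$ and $k$.
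\end{lemma}

\begin{proof}
We may assume $M>0$. The function $u:=k^{-1}\log(|s|/M)$ is $\omega$-p.s.h.\ and $\le q+\chi$ on $K$. So $u\le V+1$. Since $\rho(P)\in\Gamma$, Lemma \ref{growth} gives $u-q-\chi\le C|\rho-\rho(P)|$ near $a$.

Use the normal chart at $P$ and a frame $\mathbf e$ for which $q+\chi-\log|\mathbf e|=O(|\zeta|^2)$. On the image under $D_k$ of the unit polydisc, this weight and $\rho-\rho(P)$ are $O(1/k)$. So the holomorphic function representing $s/M$ is bounded there by a constant. Its modulus at $P$ is $1$. By Cauchy's estimates, its modulus is at least $1/2$ on the image under $D_k$ of a fixed smaller polydisc. For $c$ small, this image contains the points of $K$ whose parameters satisfy $|x|,|t-\rho(P)|\le c/k$ and $|w|\le c/\sqrt k$. They form a set of $\mu$-measure at least $c'k^{-n-e}$. As $\chi\ge0$, the lemma follows.
\end{proof}

\begin{proposition}\label{upper}
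Let $s_k\in H^0(X,L^k)$ with $\|s_k\|\le1$. Their rescalings $F_k$ are locally uniformly bounded for $k$ large. Every limit $F$ of a subsequence belongs to $\HH$ and satisfies $f(a)\|F\|_\HH^2\le1$.
\end{proposition}

\begin{proof}
Let $v$ be as in \eqref{v}. Choose $r,\eta>0$ such that $v\le V$ on $\B_{2r}$ and $v-\eta|P-b|^2$ is $\omega$-p.s.h.\ there for all $b$. For $b$ near $a$, let $\chi_b$ be equal to $|P-b|^2$ on $\{|P-b|<r\}$ and to $r^2$ elsewhere. Define
$$v_b:=\max\big(v-\eta\chi_b,\ V-\eta r^2/2\big)\ \text{ on }\{|P-b|<r\},\qquad v_b:=V-\eta r^2/2\ \text{ elsewhere}.$$
Then $v_b$ is $\omega$-p.s.h.\ on $X$ and $v_b\le V-\eta\chi_b/2$. Near $a$ we have $V-v_b\le C(|\rho|+|P-b|^2)$.

Fix a small $\epsilon>0$, and let $M_k$ be the maximum of $|s_k|e^{-k(q+\epsilon\chi_{b_k})}$ on $K$. Along the indices $k$ with $M_k\ge1$, the Bernstein-Markov property forces the maximum points to tend to $a$. By Lemma \ref{nik}, $M_k\le Ck^{(n+e)/2}$ for $k$ large.

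Put $u_k:=k^{-1}\log(|s_k|/M_k)$ and $\tau:=2\epsilon/\eta$. The function $(u_k+\tau v_{b_k})/(1+\tau)$ is $\omega$-p.s.h.\ and $\le q$ on $K$. Thus $u_k\le V+\tau(V-v_{b_k})$. By \eqref{resc}, we have locally uniformly
$$\log|F_k|\le C+A(w)+p_a(\rho^0)+C\epsilon\big(|\rho^0|+|w|^2\big)+o(1).$$
This proves the first assertion. Let $F$ be a limit. Passing to the limit on compact subsets of the model gives
\begin{equation}\label{fatou}
f(a)\int_{\rho^0\in\Gamma}|F|^2e^{-2A}\,d\sigma^0\le1.
\end{equation}

For each $w$ and each $\epsilon>0$ we have $|F(z,w)|\le C_{\epsilon,w}\,e^{p_a(y)+\epsilon|y|}$. By the Paley-Wiener-Schwartz theorem \cite[Th.~7.3.1]{Ho}, $F(\cdot,w)$ has the form \eqref{fourier} for a distribution $g(\cdot,w)$ supported in $\overline{B_a}$. For almost every $w$, \eqref{fatou} shows that $F(\cdot,w)$ is square integrable on some plane $\{y=\text{const}\}$. Hence $g(\cdot,w)\in L^2$. Since $\partial B_a$ has measure zero, the identity \eqref{planch} holds for $F$. In particular $g$ is locally square integrable in $(\xi,w)$. As $F$ is holomorphic in $w$, we get $\bar\partial_wg=0$ in the sense of distributions. So $g(\xi,\cdot)$ is entire for almost every $\xi$, and $F\in\HH$.
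\end{proof}

\begin{proposition}\label{peak}
For every $F$ in a dense subspace of $\HH$, there are sections $s_k\in H^0(X,L^k)$ whose rescalings converge locally uniformly to $F$ and such that $\|s_k\|^2\to f(a)\|F\|_\HH^2$.
\end{proposition}

\begin{proof}
Consider the functions \eqref{fourier} for which $g$ is a polynomial in $w$ with coefficients in $\mathcal C_c^\infty(B_a)$. They are dense in $\HH$, because polynomials are dense in each Fock space. Fix such an $F$, and a compact convex set $E\subset B_a$ containing the supports of the coefficients. There is $N_0$ such that, for every $N$,
\begin{equation}\label{pw}
|F(z,w)|\le C_N(1+|z|)^{-N}(1+|w|)^{N_0}e^{p_E(y)}.
\end{equation}

We work in the normal chart at $b=b_k$, with $k$ large. For $\xi\in E$ we have $(A_b+\langle\xi,\Lambda_b\rangle)(\zeta)\ge2c|w|^2-C|z|^2$. So \eqref{normal} gives
$$p_E(y)-Q_b\le p_E(\rho)-2c|w|^2+C|z|^2+o(|\zeta|^2).$$
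Put $z^2:=\sum z_j^2$. We have $\Re z^2=|x|^2-|y|^2$ and $|y|\le|\rho|+C|\zeta|^2$. If we fix $M$ large and then $r$ small, we get on $\{|\zeta|\le r\}$
$$p_E(y)-M\Re z^2-Q_b\le p_E(\rho)+C|\rho|^2-c|\zeta|^2\le V-q-c'\big(|\rho|+|\zeta|^2\big).$$
The last inequality comes from \eqref{lower}. Define a local section of $L^k$ by
$$G_k:=k^{(n+e)/2}F(kz,\sqrt k\,w)\,e^{-kMz^2}\,\mathbf e_b^k.$$
Its rescaling is $Fe^{-Mz^2/k}$, which tends to $F$. By \eqref{pw},
\begin{equation}\label{dom}
|G_k|\,e^{-kV}\le C_Nk^{(n+e)/2}(1+k|z|)^{-N}(1+\sqrt k|w|)^{N_0}e^{-c'k(|\rho|+|\zeta|^2)}.
\end{equation}
Recall that $V\le q$ on $K$. After rescaling the parameters $(x,w,t)$, the bound \eqref{dom} allows us to use dominated convergence. We obtain
\begin{equation}\label{normG}
\int_{|\zeta|\le r/3}|G_k|^2e^{-2kq}\,d\mu\longrightarrow f(a)\|F\|_\HH^2.
\end{equation}
The bound \eqref{dom} also gives $\kappa>0$ such that $|G_k|e^{-kV}\le Ce^{-2\kappa k}$ on $\{r/4\le|\zeta|\le r\}$.

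Let $\chi$ be a cut-off function supported in $\{|\zeta|<r\}$ and equal to $1$ on $\{|\zeta|\le r/2\}$. Fix $\tau\in(0,1)$ with $\tau\sup|V|\le\kappa/4$. With the additional weight $e^{-2k(1-\tau)V}$, the bundle $L^k$ has curvature at least $k\tau\omega$. For $k$ large, the H\"ormander-Demailly estimate \cite{De} provides $u_k$ with $\bar\partial u_k=\bar\partial(\chi G_k)$ and
$$\int_X|u_k|^2e^{-2k(1-\tau)V}\omega^n\le C\int_X|\bar\partial(\chi G_k)|^2e^{-2k(1-\tau)V}\omega^n.$$
Hence $\int_X|u_k|^2e^{-2kV}\omega^n\le Ce^{-3\kappa k}$. Put $s_k:=\chi G_k-u_k$. It is a global holomorphic section, and it satisfies the same integral bound outside $\{|\zeta|\le r/4\}$. The section $u_k$ is holomorphic on $\{|\zeta|<r/2\}$.

Apply the submean inequality on balls of a fixed radius, so small that $V$ and the local potentials of $\omega$ oscillate by less than $\kappa/10$ on them. We get
$$|u_k|e^{-kV}\le Ce^{-\kappa k}\ \text{ on }\{|\zeta|\le r/3\},\qquad|s_k|e^{-kV}\le Ce^{-\kappa k}\ \text{ on the rest of } X.$$
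Since $V\le q$ on $K$ and $\mu$ is finite, \eqref{normG} gives $\|s_k\|^2\to f(a)\|F\|_\HH^2$. By \eqref{resc}, the rescalings of $u_k$ tend to $0$ locally uniformly.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thmB}]
Denote by $\tilde\Pi_k(\zeta,\zeta')$ the left-hand side of \eqref{limit}, and fix $\zeta'$. The number $\tilde\Pi_k(\zeta',\zeta')$ is the maximum of $|F_k(\zeta')|^2$ over the rescalings $F_k$ of sections of norm at most $1$. Propositions \ref{upper} and \ref{peak} therefore show that it tends to $\Pi_\infty(\zeta',\zeta')/f(a)$, which is positive.

The function $\tilde\Pi_k(\cdot,\zeta')/\tilde\Pi_k(\zeta',\zeta')^{1/2}$ is the rescaling of a section of norm $1$. Any limit $F$ of these functions belongs to $\HH$ and satisfies
$$f(a)\|F\|_\HH^2\le1,\qquad F(\zeta')=\big(\Pi_\infty(\zeta',\zeta')/f(a)\big)^{1/2}.$$
So equality holds in the Cauchy-Schwarz inequality for $F(\zeta')=\langle F,\Pi_\infty(\cdot,\zeta')\rangle_\HH$. It follows that
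$$F=\Pi_\infty(\cdot,\zeta')\big/\big(f(a)\Pi_\infty(\zeta',\zeta')\big)^{1/2}.$$
Thus \eqref{limit} holds pointwise. The functions $\tilde\Pi_k$ are holomorphic in $(\zeta,\bar\zeta')$ and locally uniformly bounded by Proposition \ref{upper}. So the convergence is locally uniform. Finally, $\Pi_k^b(0,0)=\mathscr B_k(b)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corS}]
The pair $(K,q)$ is regular by Corollary \ref{regular}. Lemma \ref{nik} with $\chi=0$, applied on a finite cover of $K$, gives $\sup_K\mathscr B_k=O(k^n)$. In particular $\mu$ is a Bernstein-Markov measure. By Theorems \ref{thmA} and \ref{thmB}, the density of $n!\,k^{-n}\mathscr B_k\mu$ converges to that of $\MA(V)$, locally uniformly on the bulk. The total masses $n!\,k^{-n}\dim H^0(X,L^k)$ tend to $\int_X\omega^n$, which is the mass of $\MA(V)$ on the bulk. Scheff\'e's lemma gives the convergence in total variation. If $q=0$, the function $u=0$ shows that the bulk is $K$. The limit density is positive because $B_b$ is nonempty and open, and $J_b>0$ on $B_b$.
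\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
Take $X=\mathbb P^n$ with the Fubini-Study form, $L=\mathcal O(1)$ and $q=-\frac12\log(1+|z|^2)$. Let $K$ be $\partial\Omega$ or $\overline\Omega$. As in the previous proof, $(K,q)$ is regular and $\mu$ is a Bernstein-Markov measure. In both cases $W:=V-q$ is the Siciak function of $\overline\Omega$, and $\omega_\xi=\xi\,dd^c\rho$. The function $W$ vanishes on $\overline\Omega$, and it is positive elsewhere by polynomial convexity.

Let $b\in\partial\Omega$. Choose a strictly p.s.h.\ defining function $\rho'$ near $b$ and a small ball centered at $b$. For $\eta>0$ small, and then $\epsilon>0$ small, $u:=\epsilon(\rho'-\eta|z-b|^2)$ is strictly p.s.h., nonpositive on $\overline\Omega$, and less than $W$ on the boundary of the ball. By \eqref{glue}, $u\le W$. So $b$ is in the bulk.

Since $W=0$ on $\Omega$, \eqref{body} shows that $B_b$ is an interval $(0,T(b))$. By Theorem \ref{thmA}, $T$ is continuous and positive, and $W=T(b)\max(\rho,0)+o(|\rho|)$ at $b$. Moreover,
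$$J_b(\xi)\,\sigma=\frac{\xi^{n-1}}{(n-1)!}\,d^c\rho\wedge(dd^c\rho)^{n-1}.$$
The two limits now follow from Theorem \ref{thmB}, applied with $(d,e)=(1,0)$ and $(d,e)=(1,1)$.
\end{proof}

\end{document}
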